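\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,parskip,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\def\le{\leqslant} \def\ge{\geqslant}
\def\bQ{\mathbb Q} \def\bR{\mathbb R} \def\bZ{\mathbb Z}
\def\cA{\mathcal A} \def\cB{\mathcal B} \def\cD{\mathcal D}
\def\cK{\mathcal K} \def\cP{\mathcal P} \def\cR{\mathcal R}
\def\cS{\mathcal S}
\def\eps{\varepsilon} \def\Del{\Delta} \def\Lam{\Lambda}
\def\tet{\theta} \def\kap{\kappa}
\def\vol{\operatorname{vol}}

\begin{document}

\title[Inverse problems for sets of small doubling]
{Szemer\'edi--Trotter and sum--product inverse problems for sets of small doubling}
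\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Szemer\'edi--Trotter theorem bounds the number of incidences between points and lines in the plane. We classify the near-extremal configurations whose point set has bounded doubling: they come from grids in real number fields, with polynomial control on the field and on the density. We also obtain an inverse theorem for Solymosi's bound on the multiplicative energy of a set of reals with few sums.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the cases of near-equality in two basic inequalities of combinatorics, one for incidences and one for multiplicative energy. Both are known to be sharp for boxes in rings of algebraic integers. We prove that among sets of bounded doubling there are essentially no other examples.

\subsubsection*{Incidence geometry}

For a set $P$ of points and a set $L$ of lines in $\bR^2$, let $I(P,L)$ be the number of pairs $(p,\ell)\in P\times L$ with $p\in\ell$.

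\begin{thm}[Szemer\'edi--Trotter \cite{ST}]
If $|P|=n$ and $|L|=m$, where $n^{1/2}\le m\le n^2$, then $I(P,L)\ll (nm)^{2/3}$.
\end{thm}

Erd\H{o}s showed that a square in $\bZ^2$ attains this bound, and Elekes \cite{Ele} gave a simpler example using a rectangle. Rectangles of intermediate shapes were found by Sheffer and Silier \cite{SS}. Guth and Silier \cite{GS} then discovered that $\bZ$ can be replaced by a real quadratic ring, and Currier \cite{Cur} extended this to other number fields. The point sets in these constructions have the following form.

\begin{defn}
Let $\tet$ be a real algebraic integer of degree $d$. Its \emph{height} is the largest absolute value of a coefficient of its minimal polynomial. For $X>0$, put
\[
B_\tet(X)=\{x_0+x_1\tet+\cdots+x_{d-1}\tet^{d-1}: x_i\in\bZ,\ |x_i|\le X\}.
\]
An \emph{algebraic grid} of degree $d$ is a set
\[
G(X,Y)=B_\tet(X)v+B_\tet(Y)w,
\]
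where $v,w\in\bR^2$ are linearly independent. We say that it \emph{$\Del$-covers} $P$ if $X\ge Y\ge1$, the height of $\tet$ is at most $\Del$, we have $|G(X,Y)|\le\Del|P|$, and $P$ is contained in the union of at most $\Del$ translates of $G(X,Y)$.
\end{defn}

The \emph{inverse Szemer\'edi--Trotter problem} asks for a description of all configurations that come within a constant factor of the bound. For arbitrary $P$, there are structural results of Solymosi \cite{Sol06}, Katz and Silier \cite{KaS}, and Currier, Solymosi and Yu \cite{CSY}, but no classification. For Cartesian products, Sheffer and Silier \cite{SS} found large families of parallel or concurrent lines. Dasu, Sheffer and Shen \cite{DSS} characterised the extremal line sets when $P$ is a section of $\bZ^2$ and $m=n$. They also obtained partial results for products of generalised arithmetic progressions.

By Freiman's theorem, the dense subsets of generalised arithmetic progressions of bounded rank are exactly the sets of bounded \emph{doubling} $|P+P|/|P|$. This class contains all of the examples above. It contains much else besides, such as progressions with transcendental generators and sparse Bohr sets in $\bZ^2$.

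\begin{problem}[Inverse Szemer\'edi--Trotter for small doubling]\label{prob1}
Determine the configurations with $I(P,L)\gg(|P||L|)^{2/3}$ and $|P+P|\ll|P|$. Must they come from a number field?
\end{problem}

\subsubsection*{Sums and products}

The \emph{multiplicative energy} $E^\times(A)$ of a finite set $A\subset\bR\setminus\{0\}$ counts solutions to $a_1a_2=a_3a_4$ in $A$. Elekes and Ruzsa \cite{ER} showed that a set with few sums has many products, and Solymosi \cite{Sol09} proved for sets of at least two positive reals that
\begin{equation}\label{eq: Solymosi}
E^\times(A)\ll|A+A|^2\log|A|.
\end{equation}
The logarithm is present for $A=\{1,\dots,N\}$. This is tied to the sparseness of the multiplication table, whose order of magnitude was found by Ford \cite{For}. See Xu and Zhou \cite{XZ} for dense subsets of other arithmetic progressions.

\begin{problem}\label{prob2}
Which sets of bounded doubling have $E^\times(A)$ much larger than $|A|^2$? In particular, when is the logarithm in \eqref{eq: Solymosi} needed?
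\end{problem}

We solve Problem \ref{prob1}, and show that the same structure is forced in Problem \ref{prob2}. We do not solve the inverse Szemer\'edi--Trotter problem for arbitrary point sets.

\subsection{Main results}

No product structure is assumed in the following theorem, and the loss $\Del$ may be as large as a small power of $n$.

\begin{thm}[Inverse Szemer\'edi--Trotter for small doubling]\label{thm: main}
For every $K\ge1$ there exists $C=C(K)$ with the following property. Let $\Del\ge2$, let $P\subset\bR^2$ be a set of $n$ points with $|P+P|\le Kn$, and let $L$ be a set of $m$ lines. Suppose that
\[
\Del^Cn^{1/2}\le m\le\Del^{-C}n^2,\qquad I(P,L)\ge\Del^{-1}(nm)^{2/3},
\]
and put $k=n^{2/3}m^{-1/3}$. Then there is an algebraic grid $G(X,Y)$, of degree $d\le C$, such that:
\begin{enumerate}[(i)]
\item $G(X,Y)$ $\Del^C$-covers $P$, and $|B_\tet(Y)|\ge\Del^{-C}k$.
\item At least half of the incidences lie on lines parallel to non-zero vectors of $G(\eps X,\eps Y)$, where $\eps=\Del^Ck^{-1/d}$.
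\end{enumerate}
\end{thm}

\begin{remark}
One has to stay away from the ends of the range $n^{1/2}\le m\le n^2$. For instance, every Cartesian square attains the Szemer\'edi--Trotter bound with $m=n^{1/2}$ horizontal lines.
\end{remark}

Conversely, property (i) suffices for near-extremality. Thus we have a classification, up to the value of the exponent of $\Del$. The converse is a version of the constructions in \cite{Cur,GS}, and we prove it for completeness.

\begin{thm}[Converse]\label{thm: converse}
Let $\Del\ge2$, let $n^{1/2}\le m\le n^2$, and put $k=n^{2/3}m^{-1/3}$. Suppose that a set $P$ of $n$ points is $\Del$-covered by an algebraic grid of degree $d$ with $|B_\tet(Y)|\ge k/\Del$. Then some set $L$ of $m$ lines satisfies
\[
I(P,L)\ge\Del^{-O_d(1)}(nm)^{2/3}.
\]
\end{thm}

Next, we come to Problem \ref{prob2}.

\begin{thm}[Inverse theorem for multiplicative energy]\label{thm: energy}
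For every $K\ge1$ there exists $C=C(K)$ with the following property. Let $\Del\ge2$, and let $A\subset\bR\setminus\{0\}$ be a non-empty finite set with
\[
|A+A|\le K|A|,\qquad E^\times(A)\ge C|A|^2\left(1+\frac{\log|A|}{\Del}\right).
\]
Then $A$ is contained in the union of at most $\Del^C$ translates of a set $\xi B_\tet(X)$ of size at most $\Del^C|A|$. Here $\xi\ne0$ is real, $X\ge1$, and $\tet$ is a real algebraic integer of degree at most $C$ and height at most $\Del^C$.
\end{thm}

In particular, if $A$ is large and $E^\times(A)\ge\delta|A|^2\log|A|$, then $\bQ(\tet)$ belongs to a finite list depending only on $K$ and $\delta$. At the other extreme, the theorem shows that a sparse multiplication table is a number field phenomenon.

\begin{cor}\label{cor: table}
For every $K\ge1$ there exists $c>0$ with the following property. If a non-empty finite set $A\subset\bR\setminus\{0\}$ satisfies $|A+A|\le K|A|$ and $|AA|\le c|A|^2$, then the conclusion of Theorem \ref{thm: energy} holds with $\Del=\log|A|$.
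\end{cor}

\subsection{Key ideas and further results}

A direction is \emph{$k$-rich} for $P$ if some line in that direction contains at least $k$ points of $P$. Theorems \ref{thm: main} and \ref{thm: energy} both follow from the next statement.

\begin{thm}[Rich directions]\label{thm: directions}
For every $K\ge1$ there exists $C=C(K)$ with the following property. Let $\Del\ge2$, let $P\subset\bR^2$ be a set of $n$ points with $|P+P|\le Kn$, and let $\Del^C\le k\le\Del^{-C}n^{1/2}$. If $P$ has at least $n/(\Del k^2)$ directions that are $k$-rich, then it is $\Del^C$-covered by an algebraic grid of degree at most $C$ with $|B_\tet(Y)|\ge\Del^{-C}k$.
\end{thm}

By Freiman's theorem, we may lift $P$ to the lattice points of a convex body in $\bR^r$. The rich directions lift to rational subspaces, and we arrange for these to have a common dimension $s$. The difficulty is that the lift is only faithful at short range. The generators may satisfy long linear relations, as they do for a Bohr set, and then the geometry of $\bR^r$ need not reflect that of the plane.

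We exclude such relations by closing a cycle of three inequalities.
\begin{enumerate}
\item Shrinking the convex body, and applying Solymosi's bound for the number of rich directions, shows that $r\le2s$.
\item The subspaces in a typical cluster of consecutive directions are pairwise complementary in a space of dimension $2s$. Their cross-ratios are operators of small height, and these generate a number field of some degree $d$. The cluster lies in a $d$-parameter family of subspaces, and a covering argument forces $s\le d$.
\item Many clusters give the same field, with the same generator. Between them they account for much of the convex body, so the field acts on the rational span of the generators. Hence $2d\le r$.
\end{enumerate}
Equality must hold throughout, and this leaves no room for a relation.

Adding points on neighbouring lines is the idea of Solymosi \cite{Sol09}, and grouping consecutive lines into clusters is due to Konyagin and Shkredov \cite{KS}. The rank reduction in Section \ref{sec: reduction} is standard, see Bilu \cite{Bil} and Tao and Vu \cite{TV08}. The principle that approximate invariance under a dilation forces algebraicity goes back at least to Konyagin and {\L}aba \cite{KL}. A related passage from extremal configurations to rings of endomorphisms occurs in the work of Bays and Breuillard \cite{BB}.

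\subsection{Open problems}

\subsubsection*{Removing the doubling hypothesis}

Extremality is preserved by projective transformations and by duality, whereas small doubling is not. After applying these symmetries, does every extremal configuration in the range of Theorem \ref{thm: main} have a large subconfiguration whose point set has small doubling?

\subsubsection*{Dependence on the doubling}

Our exponents depend on $K$. It would be desirable to have bounds that are polynomial in $K\Del$.

\subsubsection*{The complex plane}

Our clusters rely on the ordering of real directions. We expect that the results also hold over $\mathbb C$, with arbitrary number fields.

\subsection{Organisation and notation}

Section \ref{sec: prelim} contains the tools that we need. We prove Theorem \ref{thm: directions} in Section \ref{sec: directions}, and deduce Theorems \ref{thm: main} and \ref{thm: energy} and Corollary \ref{cor: table} in Section \ref{sec: deductions}. Theorem \ref{thm: converse} is proved in Section \ref{sec: converse}.

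We write $x\ll y$ or $x=O(y)$ if $|x|$ is at most a constant times $y$, and $x\asymp y$ if $x\ll y\ll x$. Implied constants may depend on the dimension $r$ in Section \ref{sec: prelim}, on $K$ in Sections \ref{sec: directions} and \ref{sec: deductions}, and on $d$ in Section \ref{sec: converse}. A \emph{body} is a compact, convex, origin-symmetric set with non-empty interior in the space under consideration. The dilate of a body $\cB$ by $t$ is denoted by $t\cB$.

\section{Preliminaries}\label{sec: prelim}

\subsection{Additive combinatorics}

We use Freiman's theorem for torsion-free groups \cite[Chapter 5]{TV06}, in the following form.

\begin{thm}[Freiman, Ruzsa]\label{thm: Freiman}
Let $P\subset\bR^2$ be finite and non-empty, with $|P+P|\le K|P|$. Then $P$ lies in a translate of $\phi(\cB\cap\bZ^r)$, for some $r\ll_K1$, some linear map $\phi:\bR^r\to\bR^2$, and some body $\cB$ with $|\cB\cap\bZ^r|\ll_K|P|$.
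\end{thm}

Under the same hypothesis, the Pl\"unnecke--Ruzsa inequality \cite[Chapter 6]{TV06} gives
\begin{equation}\label{eq: PR}
|P+P-P-P|\le K^4|P|.
\end{equation}
The following lemma is Solymosi's argument from \cite{Sol09}.

\begin{lemma}\label{lem: Solymosi}
Let $Q\subset\bR^2$ be finite, with $Q=-Q$. If $J\ge2$ lines through the origin each contain at least $\kap\ge3$ points of $Q$, then $J\kap^2\le9|Q+Q|$.
\end{lemma}

\begin{proof}
The lines give $2J$ open rays, each containing at least $\kap/3$ points of $Q$. For two consecutive rays, the sums of a point from each are distinct, and lie in the open sector between the rays. These $2J$ sectors are disjoint.
\end{proof}

\subsection{Geometry of numbers}

In this subsection, $\Lam$ is a full-rank lattice in a real vector space of dimension $r$, and volume is normalised so that $\Lam$ has covolume $1$. A body $\cB$ is \emph{$\eta$-thick} if $\eta\cB\cap\Lam$ spans the space.

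\begin{lemma}\label{lem: count}
Let $\cB$ be a body.
\begin{enumerate}[(i)]
\item If $a,b>0$, then $a\cB\cap\Lam$ is covered by at most $(2a/b+1)^r$ translates of $b\cB\cap\Lam$.
\item If $\cB$ is $\eta$-thick and $t\ge\eta$, then $|t\cB\cap\Lam|\asymp t^r\vol\cB$.
\item Suppose that $\cB=\cK-\cK$, where $\cK$ is compact and convex. If $\cB$ is $\eta$-thick and $\eta$ is sufficiently small in terms of $r$, then $|\cK\cap\Lam|\gg\vol\cB$.
\item If $\cB'\subseteq\cB$ is a body and $\vol\cB\le a\vol\cB'$, then $\cB\subseteq O(a)\cB'$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), take a maximal subset of $a\cB\cap\Lam$ whose non-zero differences lie outside $b\cB$, and compare volumes.

For (ii), some translate of $(t/2)\cB$ contains at least $(t/2)^r\vol\cB$ lattice points, and their differences lie in $t\cB$. In the other direction, the lattice has a fundamental domain inside $r\eta\cB$. Its translates by the points of $t\cB\cap\Lam$ are disjoint subsets of $(t+r\eta)\cB$.

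For (iii), recall that if $c$ is the centroid of $\cK$ then $c-\cK\subseteq r(\cK-c)$. Hence $\cK$ contains $c+\cB/(r+1)$. There is a lattice point in $c+r\eta\cB$, so $\cK$ contains a lattice translate of $\cB/(2r+2)$. Now apply (ii).

For (iv), John's theorem allows us to assume that $\cB'$ lies between the Euclidean balls of radii $1$ and $\sqrt r$. If $x\in\cB$, then the convex hull of $x$ and the unit ball has Euclidean volume $\gg|x|$, so $|x|\ll a$.
\end{proof}

The next lemma converts approximate invariance into a grid. For $q\in\mathbb N$, a linear operator $\Psi$ is \emph{$q$-tame} for $(\cB,\Lam)$ if
\[
\Psi\cB\subseteq q\cB,\qquad q\Psi\Lam\subseteq\Lam.
\]

\begin{lemma}\label{lem: module}
Let $\cB$ be $1$-thick, and let $\Psi$ be $q$-tame for $(\cB,\Lam)$, where $q\ge2$. Suppose that the minimal polynomial of $\Psi$ is irreducible over $\bQ$ and has degree $d$. Put $e=r/d$. Then there exist $v_1,\dots,v_e\in\bQ\Lam$ and $X_1\ge\cdots\ge X_e\ge1$ such that
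\[
\cB\cap\Lam\subseteq\Big\{\sum_{j=1}^e\sum_{i=0}^{d-1}x_{ij}\Psi^iv_j: x_{ij}\in\bZ,\ |x_{ij}|\le X_j\Big\}
\]
and $(X_1\cdots X_e)^d\le q^{O(1)}|\cB\cap\Lam|$.
\end{lemma}

\begin{proof}
The space $\bQ\Lam$ has dimension $e$ over the field $\bQ[\Psi]$. Using the norm with unit ball $\cB$, let $u_j$ be a shortest vector of $\Lam$ outside the $\bQ[\Psi]$-span of $u_1,\dots,u_{j-1}$, and let $\nu_j$ be its length. Then $\nu_1\le\cdots\le\nu_e\le1$. The successive minimum of index $(j-1)d+1$ is at least $\nu_j$, so Minkowski's second theorem gives
\[
\vol\cB\ll\Pi:=(\nu_1\cdots\nu_e)^{-d}.
\]
The vectors $q^d\Psi^iu_j$, for $0\le i<d$ and $1\le j\le e$, generate a sublattice of $\Lam$ of some finite index $a$. The parallelepiped
\[
\cP=\Big\{\sum_{i,j}x_{ij}\Psi^iu_j: x_{ij}\in\bR,\ |x_{ij}|\le1/\nu_j\Big\}
\]
lies in $rq^d\cB$, and has volume $2^raq^{-dr}\Pi$. It follows that $a\le q^{O(1)}$, that $\Pi\le q^{O(1)}\vol\cB$, and that $\vol\cB\le q^{O(1)}\vol\cP$.

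By Lemma \ref{lem: count}(iv), we have $\cB\subseteq b\cP$ for some $b$ with $1\le b\le q^{O(1)}$. If $u\in\cB\cap\Lam$, then $au$ is an integer combination of the $\Psi^iu_j$ and lies in $ab\cP$. Take $v_j=u_j/a$ and $X_j=ab/\nu_j$. The bound on $X_1\cdots X_e$ follows from Lemma \ref{lem: count}(ii).
\end{proof}

\subsection{Semialgebraic geometry}

We require the following covering bound \cite[Corollary 5.7]{YC}. Consider a semialgebraic subset of the unit cube in $\bR^a$ that has dimension at most $d$, and is defined using at most $b$ polynomials of degree at most $b$. For $0<\eps\le1$, it can be covered by $O_{a,b}(\eps^{-d})$ balls of radius $\eps$.

\begin{lemma}\label{lem: entropy}
Let $U=V_1\oplus V_2$ be a Euclidean space of dimension at most $r$, where the sum need not be orthogonal. Let $\mathcal H$ be a real vector space of linear maps $V_1\to V_2$, with $\dim\mathcal H\le d$, and let $0<\eps\le1$. Then the graphs of the maps in $\mathcal H$ can be partitioned into $O(\eps^{-d})$ classes, so that the orthogonal projections onto two graphs in the same class differ by at most $\eps$ in operator norm.
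\end{lemma}

\begin{proof}
In orthonormal coordinates on $U$, the graph of $h\in\mathcal H$ is the column space of a full-rank matrix $J$ that depends affinely on $h$. The projection onto it is $J(J^{\mathsf T}J)^{-1}J^{\mathsf T}$, which is a rational function of $h$ of degree $O(1)$ with entries in $[-1,1]$. By the Tarski--Seidenberg theorem, the image of this function is a semialgebraic set of complexity $O(1)$. Its dimension is at most $d$, so the covering bound applies.
\end{proof}

\section{An inverse theorem for rich directions}\label{sec: directions}

In this section, we prove Theorem \ref{thm: directions}.

\subsection{Notation and reduction steps}\label{sec: reduction}

Let $R$ be an integer that is sufficiently large in terms of $K$, and let $C$ be sufficiently large in terms of $K$ and $R$. Implied constants do not depend on $R$ or $C$ unless a subscript indicates otherwise. Our first task is to find a convenient model for $P$.

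\begin{prop}\label{prop: model}
Under the hypotheses of Theorem \ref{thm: directions}, there exists $H$ with $\max(\Del,R)\le H\le\Del^{O_R(1)}$ for which the following holds. Put $\eta=H^{-R}$. There exist $r\ll1$, a linear map $\phi:\bR^r\to\bR^2$, a body $\cB\subset\bR^r$, an integer $s\ge1$, a real number $\kap\ge\max(3,k/H)$, and a set $\cD$ of lines through the origin of $\bR^2$, such that:
\begin{enumerate}[(a)]
\item $P$ is covered by at most $H$ translates of $\phi(\cB\cap\bZ^r)$, and
\[
N:=|\cB\cap\bZ^r|\le Hn.
\]
\item $\cB$ is $\eta$-thick, and $\phi(u)\ne0$ for all non-zero $u\in\eta^{-1}\cB\cap\bZ^r$.
\item $|\cD|\ge N/(H\kap^2)$ and $|\cD|\ge\eta^{-1}$.
\item For each $\ell\in\cD$ there is an $s$-dimensional subspace $V_\ell$, spanned by vectors of $\eta\cB\cap\bZ^r$, such that $\phi(V_\ell)\subseteq\ell$ and $|V_\ell\cap\cB\cap\bZ^r|\ge\kap$.
\end{enumerate}
\end{prop}

\begin{proof}
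Say that a triple $(r,\phi,\cB_0)$ has \emph{cost} $D$ if $P$ is covered by at most $D$ translates of $\phi(\cB_0\cap\bZ^r)$ and $|\cB_0\cap\bZ^r|\le Dn$. Say that it is \emph{$T$-regular} if $\cB_0$ is $T^{-1}$-thick and $\phi$ does not vanish at any non-zero point of $T\cB_0\cap\bZ^r$. Triples of rank $r=0$ are allowed, and are regular.

If a triple of cost $D$ is not $T$-regular, where $T\ge1$, then there is a triple of smaller rank and cost $D(2T+3)^r$. Indeed, if thickness fails, we restrict to the span of $T^{-1}\cB_0\cap\bZ^r$ and use Lemma \ref{lem: count}(i). Otherwise $\phi$ vanishes at a primitive vector $u\in T\cB_0$, and we pass to the quotient by $\bR u$. Every lattice point in the image of $\cB_0$ lifts to a lattice point of $(T+1)\cB_0$, so Lemma \ref{lem: count}(i) again gives the claim.

Theorem \ref{thm: Freiman} supplies a triple of rank at most $r_0\ll1$ and cost $O(1)$. Increase the cost, if necessary, so that it is at least $\max(\Del,R,5,(r_0+1)^2)$, and put $R_1=(4r_0+5)R+1$. Whenever the current triple has cost $D$ and is not $D^{R_1^{r_0+1}}$-regular, we reduce its rank. After at most $r_0$ steps we reach a triple $(r,\phi,\cB_0)$, of cost $D\le\Del^{O_R(1)}$, which is $D^{R_1^{r_0+1}}$-regular.

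Represent each $k$-rich direction by a line $\ell$ through the origin, and put $\Lam_\ell=\{u\in\bZ^r:\phi(u)\in\ell\}$. Some translate of $\phi(\cB_0\cap\bZ^r)$ contains at least $k/D$ points of a line parallel to $\ell$. Taking differences gives
\[
|\Lam_\ell\cap2\cB_0|\ge k/D.
\]
The spans of $\Lam_\ell\cap D^{-R_1^j}\cB_0$, for $0\le j\le r_0+1$, are nested. Hence there exists $j\le r_0$ such that the spans with indices $j$ and $j+1$ coincide, and we call this space $V_\ell$. Let $\cD$ be a largest set of directions sharing the same $j$ and the same value $s$ of $\dim V_\ell$. Set
\[
E=D^{R_1^j},\qquad\cB=E^{-1}\cB_0,\qquad H=E^{4r_0+5},\qquad\kap=kE^{-2r_0-1},
\]
and note that $\eta=E^{1-R_1}$.

Property (b) follows from regularity. Properties (a) and (d) follow from Lemma \ref{lem: count}(i), since $(4E+1)^r\le E^{2r_0}$. Finally, as $N\le En$, we have
\[
|\cD|\ge\frac{n}{(r_0+1)^2\Del k^2}\ge\frac{n}{E^2k^2}\ge\frac N{H\kap^2}.
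\]
Since $\Del^C\le k\le\Del^{-C}n^{1/2}$ and $C$ is large, we also have $|\cD|\ge\eta^{-1}$ and $\kap\ge3$. The latter implies that $s\ge1$.
\end{proof}

We fix these data for the rest of the section, and write $x\lesssim y$ if $x\le H^{O(1)}y$. The exponent here depends only on $K$. Consequently, any quantity that is $\lesssim1$ is much smaller than $\eta^{-1}$. Note also that $H\ge R$ exceeds any given constant depending on $K$.

\begin{lemma}[First inequality]\label{lem: first}
We have $r\le2s$.
\end{lemma}

\begin{proof}
Let $Q=\phi(\eta\cB\cap\bZ^r)$. By (b), (d) and Lemma \ref{lem: count}(ii), each line of $\cD$ contains $\gg\eta^s\kap$ points of $Q$, and at least three. Moreover $|Q+Q|\ll\eta^rN$. Lemma \ref{lem: Solymosi} and (c) now give
\[
\frac N{H\kap^2}\,\eta^{2s}\kap^2\ll\eta^rN,
\]
or $\eta^{2s-r}\ll H$. As $\eta=H^{-R}$, this forces $r\le2s$.
\end{proof}

\subsection{Clusters}

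Put $M=\lceil H^r\rceil$, so that $M\lesssim1$. Choose an open half-plane whose boundary is a line through the origin not belonging to $\cD$. Each line of $\cD$ meets it in a ray. Order these rays by angle, and divide them into \emph{clusters} of $M$ consecutive rays, discarding fewer than $M$. By (c), there are at least $N/(2HM\kap^2)$ clusters.

Each cluster spans a closed convex cone $\Gamma$, and two such cones meet only at the origin. Call a cluster \emph{light} if at most $4HM\kap^2$ non-zero points $u\in\cB\cap\bZ^r$ satisfy $\phi(u)\in\Gamma$. By (b), no point is counted for two clusters. Therefore
\begin{equation}\label{eq: light}
\#\{\text{light clusters}\}\ge\frac N{4HM\kap^2}.
\end{equation}

Until Section \ref{sec: global}, we work with a fixed light cluster $\ell_1,\dots,\ell_M$. Write
\[
V_i=V_{\ell_i},\qquad\cB_i=\cB\cap V_i,\qquad U=V_1+\cdots+V_M,\qquad\Lam=U\cap\bZ^r,
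\]
and normalise volume on $U$ so that $\Lam$ has covolume $1$. Define
\[
\cK=\{u\in\cB\cap U:\phi(u)\in\Gamma\},\qquad\cS=\cK-\cK.
\]
We have $0\in\cK$, and if $u\in\cB_i$ then $u$ or $-u$ lies in $\cK$. Thus
\[
\cB_i\subseteq\cS\subseteq2\cB\qquad(1\le i\le M),
\]
and $\cS$ is an $\eta$-thick body in $U$. As the cluster is light, Lemma \ref{lem: count} yields
\begin{equation}\label{eq: S small}
|\cS\cap\Lam|\asymp\vol\cS\ll HM\kap^2.
\end{equation}

We call an operator on $U$ \emph{tame} if it is $q$-tame for $(\cS,\Lam)$, for some $q\lesssim1$. A product of $O(1)$ tame operators is tame. So is a linear combination of $O(1)$ tame operators with integer coefficients of size $\lesssim1$.

\begin{lemma}\label{lem: projections}
If $i\ne j$, then $U=V_i\oplus V_j$. Moreover, the projection $\pi_{ij}$ onto $V_i$ along $V_j$ is tame.
\end{lemma}

\begin{proof}
Let $U'$ be either $U$ or $V_i+V_j$, and let $t\in\{\eta,1/(2\eta)\}$. The lines $\ell_i$ and $\ell_j$ are independent, and $\phi$ is injective on $t\cB\cap\bZ^r$ by (b). Hence the sums
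\[
u_i+u_j\qquad(u_i\in t\cB_i\cap\Lam,\quad u_j\in t\cB_j\cap\Lam)
\]
are distinct. They lie in $2t\cS\cap U'$, and $\cS\cap U'$ is $\eta$-thick in $U'$. By Lemma \ref{lem: count}(ii) and \eqref{eq: S small}, we obtain
\[
t^{2s}\kap^2\ll t^{\dim U'}|\cS\cap U'\cap\Lam|\ll t^{\dim U'}HM\kap^2.
\]
Using both values of $t$ shows that $\dim U'=2s$. This proves the first assertion.

Let $a$ be the index of $(\Lam\cap V_i)\oplus(\Lam\cap V_j)$ in $\Lam$. Lemma \ref{lem: count}(ii), applied in $V_i$ and in $V_j$, gives
\[
a\kap^2\ll\vol(\cB_i+\cB_j)\le\vol(2\cS)\lesssim\kap^2.
\]
Hence $a\lesssim1$. By Lemma \ref{lem: count}(iv), we also have $\cS\subseteq b(\cB_i+\cB_j)$ for some $b\lesssim1$. Now $a\pi_{ij}\Lam\subseteq\Lam$ and $\pi_{ij}\cS\subseteq b\cB_i\subseteq b\cS$.
\end{proof}

Although $\phi$ may vanish at long lattice vectors, it detects every tame operator.

\begin{lemma}\label{lem: faithful}
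If $Z$ is tame and $\phi Z=0$, then $Z=0$.
\end{lemma}

\begin{proof}
Suppose that $Z$ is $q$-tame, where $q\lesssim1$. For $u\in\eta\cS\cap\Lam$, the vector $qZu$ lies in $\Lam\cap q^2\eta\cS\subseteq\bZ^r\cap\cB$, and $\phi$ vanishes at it. By (b), it is zero. Such vectors $u$ span $U$.
\end{proof}

\subsection{The field of a cluster}

Let $3\le i\le M$. By Lemma \ref{lem: projections}, the space $V_i$ is the graph of an isomorphism $T_i:V_1\to V_2$, and
\[
T_i=\pi_{21}\pi_{i2}|_{V_1},\qquad T_i^{-1}=\pi_{12}\pi_{i1}|_{V_2}.
\]
The \emph{cross-ratio operator}
\[
Y_i=T_3^{-1}T_i\pi_{12}+T_iT_3^{-1}\pi_{21}
\]
is therefore tame. It preserves $V_1$ and $V_2$, and $Y_3$ is the identity.

In the plane, the line $\ell_i$ is the graph of an isomorphism $t_i:\ell_1\to\ell_2$, and $t_i=\lambda_it_3$ for some $\lambda_i\in\bR$. Since $\phi(V_j)\subseteq\ell_j$ for all $j$, we have $\phi T_i=t_i\phi$ on $V_1$. Hence $\phi Y_i=\lambda_i\phi$ on $U$.

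Let $\cA$ be the $\bQ$-algebra generated by $Y_3,\dots,Y_M$. As $\phi$ is non-zero on $U$, there is a homomorphism $\chi:\cA\to\bR$ determined by
\[
\phi Z=\chi(Z)\phi\qquad(Z\in\cA).
\]
The algebra $\cA$ acts faithfully on $\bQ\Lam$, so its dimension $e$ is at most $r^2$. Thus $F=\chi(\cA)$ is a real number field. Let $d$ be its degree.

\begin{lemma}\label{lem: field}
We have $\dim_\bQ\cA=d$. Moreover, there is a tame operator $\Theta\in\cA$ such that $\Theta\Lam\subseteq\Lam$ and $F=\bQ(\tet)$, where $\tet=\chi(\Theta)$ is an algebraic integer of height $\lesssim1$.
\end{lemma}

\begin{proof}
The span of the monomials of degree at most $j$ in the $Y_i$ increases strictly with $j$ until it equals $\cA$. So $\cA$ has a basis consisting of monomials of degree less than $r^2$. Clearing denominators gives a basis $Z_1,\dots,Z_e$ of tame operators that map $\Lam$ into itself.

For a positive integer $b$, consider the operators
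\begin{equation}\label{eq: combinations}
Z=c_1Z_1+\cdots+c_eZ_e\qquad(c_1,\dots,c_e\in\{1,\dots,b\}).
\end{equation}
By the Cayley--Hamilton theorem, $\chi(Z)$ is a root of the characteristic polynomial of $Z$, which is monic and integral. So $\chi(Z)$ is an algebraic integer whose conjugates are eigenvalues of $Z$, and these have size $\lesssim b$.

Two distinct algebraic integers in $F$ differ by at least $1$ under some embedding. By packing, $\chi(Z)$ therefore takes $\lesssim b^d$ values. If $e>d$, then for some $b\lesssim1$ two of the $b^e$ operators \eqref{eq: combinations} have the same image under $\chi$. Their difference contradicts Lemma \ref{lem: faithful}. Hence $e=d$.

Finally, the product of $\sigma(\chi(Z))-\sigma'(\chi(Z))$, over pairs of distinct embeddings $\sigma,\sigma'$ of $F$, is a non-zero polynomial in $c_1,\dots,c_d$ of degree less than $d^2$. It cannot vanish on all of $\{1,\dots,d^2\}^d$. A point at which it does not vanish provides $\Theta$.
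\end{proof}

We now use the fact that a cluster contains many lines to show that its field cannot be too small.

\begin{lemma}[Second inequality]\label{lem: second}
We have $s\le d$.
\end{lemma}

\begin{proof}
By John's theorem, we can give $U$ a Euclidean structure in which $\cS$ lies between the balls of radii $r^{-1/2}$ and $1$. For $i\ge3$, we have $T_i=T_3Y_i|_{V_1}$. By Lemma \ref{lem: field}, these maps lie in a real vector space of dimension at most $d$. We apply Lemma \ref{lem: entropy}, with
\[
\eps=(HM)^{-1/s},
\]
to partition $V_3,\dots,V_M$ into $O(\eps^{-d})$ classes.

Choose a member $V$ of one class, and define
\[
\cS'=\{u\in\cS:\operatorname{dist}(u,V)\le\eps\}.
\]
Then $\cB_i\subseteq\cS'$ for every $V_i$ in the class. As $V$ has codimension $s$ in $U$, the bound \eqref{eq: S small} gives
\[
\vol\cS'\ll\eps^s\vol\cS\ll\kap^2.
\]
Further, the body $\cS'$ contains $\eps\cS\supseteq\eta\cS$, so it is $1$-thick. The set $Q=\phi(\cS'\cap\Lam)$ therefore satisfies $|Q+Q|\ll\kap^2$. It has at least $\kap$ points on $\ell_i$ whenever $V_i$ is in the class. By Lemma \ref{lem: Solymosi}, the class has $O(1)$ members.

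Summing over the classes yields $M\ll(HM)^{d/s}$. If $d\le s-1$, then this implies that $M\ll H^{s-1}\le H^{r-1}$. That is impossible, since $M\ge H^r$ and $H$ is large.
\end{proof}

\subsection{From clusters to a grid}\label{sec: global}

Lemma \ref{lem: field} attaches to each light cluster an algebraic integer of degree $O(1)$ and height $\lesssim1$. There are $\lesssim1$ such numbers. By \eqref{eq: light}, some $\tet$ is attached to $\gtrsim N/\kap^2$ light clusters. We fix this $\tet$, and let $d$ be its degree.

For one of these clusters, consider the sums $u=u_1+u_2$, where $u_i\in\cB_i\cap\bZ^r$ and $\phi(u_i)$ lies on the chosen ray of $\ell_i$. There are $\gg\kap^2$ of them. Each satisfies
\[
u\in2\cB\cap\bZ^r,\qquad\phi(u)\in\Gamma\setminus\{0\},
\]
so different clusters give different sums. By considering $\Theta u$, we obtain $q\lesssim1$ and a set $S\subseteq2\cB\cap\bZ^r$ such that
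\begin{equation}\label{eq: S}
|S|\gtrsim N,\qquad\tet\phi(S)\subseteq\phi(q\cB\cap\bZ^r).
\end{equation}

\begin{lemma}[Closing the cycle]\label{lem: third}
The set $S$ spans $\bQ^r$, and the space $W=\phi(\bQ^r)$ satisfies $\tet W\subseteq W$. Moreover $r=2d$, and $\phi$ is injective on $\bQ^r$.
\end{lemma}

\begin{proof}
Suppose that $S$ lies in a proper subspace. By (b), there exists $u\in\eta\cB\cap\bZ^r$ outside that subspace. The sets $S+ju$, for integers $j$ with $0\le j\le\eta^{-1}$, are disjoint subsets of $3\cB\cap\bZ^r$. Hence $|S|\ll\eta N$, contradicting \eqref{eq: S}.

Thus $\phi(S)$ spans $W$ over $\bQ$, and \eqref{eq: S} shows that $\tet W\subseteq W$. So $W$ is a vector space over $\bQ(\tet)$. It contains non-zero vectors on two distinct lines of $\cD$, so its dimension over $\bQ(\tet)$ is at least $2$. By Lemmata \ref{lem: first} and \ref{lem: second}, we have
\[
2d\le\dim_\bQ W\le r\le2s\le2d,
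\]
and equality holds throughout.
\end{proof}

Multiplication by $\tet$ on $W$ now pulls back to a rational operator $\Psi$ on $\bR^r$, with the same minimal polynomial as $\tet$. We check that it is tame on the whole of $\cB$. Put
\[
\Lam'=\{u\in\bZ^r:\Psi u\in\bZ^r\},\qquad\cB'=\{u\in2\cB:\Psi u\in q\cB\}.
\]
By \eqref{eq: S} and injectivity, we have $S\subseteq\cB'\cap\Lam'$. As $S$ spans, Lemma \ref{lem: count}(ii) gives
\[
N\lesssim|S|\ll\frac{\vol\cB'}{[\bZ^r:\Lam']},\qquad\vol\cB'\le\vol(2\cB)\ll N,
\]
where volume is now the usual one on $\bR^r$. Therefore $[\bZ^r:\Lam']\lesssim1$. By Lemma \ref{lem: count}(iv), we also have $\cB\subseteq b\cB'$ for some $b\lesssim1$. Hence $\Psi$ is $q'$-tame for $(\cB,\bZ^r)$, for some $q'\lesssim1$.

We apply Lemma \ref{lem: module} with $e=2$, and then apply $\phi$. This yields
\[
\phi(\cB\cap\bZ^r)\subseteq B_\tet(X)v+B_\tet(Y)w,\qquad X\ge Y\ge1,\qquad(XY)^d\lesssim N\lesssim n.
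\]
The set on the left does not lie on a line, so $v$ and $w$ are linearly independent. Some line of $\cD$ is not parallel to $v$. It contains at least $\kap$ points of the grid, and their $w$-coordinates are distinct. Hence $|B_\tet(Y)|\ge\kap\ge k/H$.

By (a), the grid $H^{O(1)}$-covers $P$. Since $H\le\Del^{O_R(1)}$ and $C$ is large in terms of $K$ and $R$, the proof of Theorem \ref{thm: directions} is complete.

\section{Incidences and multiplicative energy}\label{sec: deductions}

We begin by placing coordinates on an algebraic grid $G=G(X,Y)$ of degree $d$. We have $G=\psi(\cR\cap\bZ^{2d})$, where $\cR=[-X,X]^d\times[-Y,Y]^d$ and
\[
\psi(x,y)=\sum_{i=0}^{d-1}(x_i\tet^iv+y_i\tet^iw).
\]
The map $\psi$ identifies $\bQ^{2d}$ with a two-dimensional vector space over $\bQ(\tet)$. For a line $\ell$ through the origin, the lattice
\[
\Lam(\ell)=\{u\in\bZ^{2d}:\psi(u)\in\ell\}
\]
spans a proper $\bQ(\tet)$-subspace, so its rank is $0$ or $d$.

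\subsection{Incidences}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Let $C_1$ be the constant from Theorem \ref{thm: directions}, and let $C$ be large in terms of $C_1$. Observe that
\[
(nm)^{2/3}=mk=n^2/k^2,\qquad\Del^{C/3}\le k\le\Del^{-C/3}n^{1/2}.
\]
Put $k_0=k/(2\Del)$. Lines containing fewer than $k_0$ points of $P$ contribute at most $mk_0\le I(P,L)/2$ incidences, and the lines in any one direction contribute at most $n$. The number of $k_0$-rich directions is therefore at least
\[
\frac{I(P,L)}{2n}\ge\frac n{2\Del k^2}\ge\frac n{\Del^6k_0^2}.
\]
Theorem \ref{thm: directions}, applied with $\Del^6$ and $k_0$, gives (i).

For (ii), consider a line with at least $k_0$ points of $P$, and let $\ell$ be its parallel through the origin. At least $k_0\Del^{-6C_1}\ge2$ of these points lie in one translate of $G$, so
\[
|\Lam(\ell)\cap2\cR|\ge k_0\Del^{-6C_1}.
\]
Let $\mu\le2$ be minimal such that $\mu\cR$ contains a non-zero point of $\Lam(\ell)$. Lemma \ref{lem: count}(i) gives $|\Lam(\ell)\cap2\cR|\le(6/\mu)^d$. Hence $\mu\le\Del^Ck^{-1/d}$, as required.
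\end{proof}

\subsection{Multiplicative energy}

\begin{proof}[Proof of Theorem \ref{thm: energy}]
Let $P=A\times A$ and $n=|A|^2$, so that $|P+P|\le K^2n$. Let $C_1$ be the constant from Theorem \ref{thm: directions} for doubling $K^2$. We have $E^\times(A)=\sum_\ell|P\cap\ell|^2$, where $\ell$ runs over the lines through the origin.

For each power of two $k\le|A|$, let $J_k$ count those $\ell$ for which $k\le|P\cap\ell|<2k$. Then
\begin{equation}\label{eq: dyadic}
k^2J_k\ll n.
\end{equation}
This is trivial if $k\le2$ or $J_k\le1$. Otherwise it follows from \eqref{eq: PR} and Lemma \ref{lem: Solymosi}, with $Q=P-P$. Put
\[
\Del_k=\min\big(\Del,\ k^{1/C_1},\ (|A|/k)^{1/C_1}\big).
\]
Suppose that $k^2J_k<n/\Del_k$ whenever $\Del_k\ge2$. Using \eqref{eq: dyadic} for the other values of $k$, we obtain
\[
E^\times(A)\ll n\sum_k\Del_k^{-1}\ll n\left(1+\frac{\log|A|}\Del\right).
\]
This contradicts the hypothesis when $C$ is large. Hence Theorem \ref{thm: directions} applies with some $k$ and $\Del_k$, and $P$ is $\Del^{C_1}$-covered by an algebraic grid $G$ of degree $d\le C_1$.

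It remains to pass from $P$ to $A$. For the rest of the proof, we write $x\lesssim y$ if $x\le\Del^{O(1)}y$. Let $\Lam_1$ and $\Lam_2$ be the lattices $\Lam(\ell)$ for the horizontal and vertical axes. A row of $P$ is covered by $\lesssim1$ translates of $\psi(\Lam_1\cap2\cR)$, and a column by $\lesssim1$ translates of $\psi(\Lam_2\cap2\cR)$. So both of these sets have size $\gtrsim|A|$. On the other hand,
\[
|\Lam_1\cap2\cR|\cdot|\Lam_2\cap2\cR|\le|4\cR\cap\bZ^{2d}|\lesssim|A|^2.
\]
Therefore $|\Lam_1\cap2\cR|\lesssim|A|$.

If $\Lam_1\cap2\cR=\{0\}$, then $|A|\lesssim1$ and we may take $\xi=X=1$. Otherwise $\Lam_1$ has rank $d$. Multiplication by $\tet$ defines an operator $\Psi$ that maps $\Lam_1$ into itself, and $\Psi\cR\subseteq q\cR$ for some integer $q$ with $2\le q\lesssim1$. Applying powers of $\Psi$ to a non-zero point of $\Lam_1\cap2\cR$, we see that $\Lam_1\cap2q^d\cR$ spans $\bR\Lam_1$. By Lemma \ref{lem: count}(i), this set has size $\lesssim|A|$.

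We now apply Lemma \ref{lem: module} in $\bR\Lam_1$, with $e=1$. It gives
\[
\psi(\Lam_1\cap2\cR)\subseteq\xi B_\tet(X')\times\{0\},
\]
where $\xi\ne0$, $X'\ge1$ and $|B_\tet(X')|\lesssim|A|$. Thus $A$ is covered by $\lesssim1$ translates of $\xi B_\tet(X')$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: table}]
The Cauchy--Schwarz inequality gives
\[
E^\times(A)\ge|A|^4/|AA|\ge|A|^2/c.
\]
Moreover $|A|\ge1/c$, since $|AA|\ge|A|$. If $c$ is small in terms of $K$, then Theorem \ref{thm: energy} applies with $\Del=\log|A|\ge2$.
\end{proof}

\section{Algebraic grids are extremal}\label{sec: converse}

In this section, we prove Theorem \ref{thm: converse}, writing $x\lesssim y$ if $x\le\Del^{O_d(1)}y$. Note that $1\le k\le n^{1/2}$. Put $t=\min(Y,k^{1/d})$, so that $t\ge1$ and $k\lesssim t^d\le k$. The grid $Q=G(X/t,Y/t)$ satisfies
\[
|Q|\gtrsim n/k^2,\qquad|Q+Q|\le4^d|Q|.
\]

We first count its directions. Suppose that exactly $J$ lines through the origin contain a non-zero point of $Q$, and let $j_1\ge\cdots\ge j_J\ge3$ be the numbers of points of $Q$ on them. Both sides of $Q$ have at least three elements, so $j_1\le|Q|/3$. For $i\ge2$, Lemma \ref{lem: Solymosi} gives $j_i\ll(|Q|/i)^{1/2}$. Summing over $i$, we find that $|Q|\ll(J|Q|)^{1/2}$. Therefore $J\gg|Q|\gtrsim n/k^2$.

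Next, let $u\in Q\setminus\{0\}$. As $\tet$ has height at most $\Del$, there exists $c\lesssim1$ such that $B_\tet(t)u\subseteq G(cX,cY)$. A line that is parallel to $u$ and meets $G(X,Y)$ thus contains at least $t^d\gtrsim k$ points of $G((c+1)X,(c+1)Y)$. The latter grid has $\lesssim n$ points. It follows that $G(X,Y)$, and hence $P$, is covered by $\lesssim n/k$ lines parallel to $u$.

Take these covering lines for $\min(J,\lceil n/k^2\rceil)$ different directions. We obtain $\lesssim n^2/k^3=m$ lines, which together have $\gtrsim n^2/k^2=(nm)^{2/3}$ incidences with $P$. If there are more than $m$ of them, we keep the $m$ richest, and if there are fewer, we add arbitrary lines. This completes the proof of Theorem \ref{thm: converse}.

\end{document}
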